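\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\one{\mathbf{1}}
\def\tr{\operatorname{tr}}
\def\diag{\operatorname{diag}}
\def\half{\tfrac12}

\begin{document}

\title{The Capacity of Compute-and-Forward\\ Above a Constant Signal-to-Noise Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Compute-and-forward lets a relay decode the sum of $L$ messages, sent at power $P$ over a unit-gain Gaussian multiple-access channel, at rate $\frac12\log(\frac1L+P)$. The cut-set bound is $\frac12\log(1+P)$, and whether the gap can be closed has been a long-standing question. This paper shows that the lattice rate is exactly the capacity for $P\ge 30$ and every $L$, and for $P\ge 121/18$ when $L=2$. More generally, we determine the entire computation capacity region, for any number of transmitters and any channel gains, provided that every received signal-to-noise ratio is at least $30$. The converse holds for arbitrary codes. For two transmitters with equal gains, we also show that the cut-set bound is not achievable at any power, and we give a code that strictly beats decoding both messages at every power.
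\end{abstract}

\begin{IEEEkeywords}
Compute-and-forward, reliable computation, nested lattice codes, converse, auxiliary receivers, sparse superposition codes.
\end{IEEEkeywords}

\section{Introduction}

A relay that hears several transmitters at once often needs only one equation of their messages. Nazer and Gastpar \cite{ng11} showed that nested lattice codes deliver such an equation at a high rate. Their main theorem states that, with channel vector $h\in\R^L$, power $P$ and unit noise variance, the equation with coefficient vector $a\in\mathbb Z^L$ can be decoded at any rate below
\begin{align}
\max_{\alpha\in\R}\ \half\log^+\frac{P}{\alpha^2+P\|\alpha h-a\|^2}. \label{e:ng}
\end{align}
For $h=a=(1,1)$ this is $\half\log^+(\half+P)$, while the cut-set bound is $\half\log(1+P)$. They record the achievability of the latter as an open problem \cite[Remark 4]{ng11}.

In this paper we answer that question in the negative, and we strengthen their achievability theorem to a capacity theorem. Once every received signal-to-noise ratio (SNR) exceeds an absolute constant, no code does better than \eqref{e:ng}, provided the stronger transmitters are allowed to reduce their power. This is an exact equality at finite SNR.

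The idea of the converse is that a code which works for one channel must almost work for nearby channels. We introduce one auxiliary relay per transmitter. The $\ell$th of them hears transmitter $\ell$ more weakly than the true relay does, so its cut-set bound is smaller. Concavity of mutual information in the SNR matrix limits the average uncertainty that these relays have about the equation. The resulting bound equals the lattice rate plus terms that measure how far the codebooks are from Gaussian. We remove these terms by adding two instances of the bound.

\subsection{Related Work}

The rate $\half\log(\half+P)$ was obtained for the two-way relay channel by Wilson \emph{et al.} \cite{wnps10}, who also improved it at low SNR by time-sharing with a code for decoding both messages. Nam, Chung, and Lee \cite{ncl10} treated unequal powers. Zhu and Gastpar \cite{zg17} and Nazer \emph{et al.} \cite{ncnc16} enlarged the region of \cite{ng11} by giving the transmitters different shaping lattices. Nested linear codes with general input distributions were developed by Padakandla and Pradhan \cite{pp13}, Lim \emph{et al.} \cite{lfpng18}, and Pastore \emph{et al.} \cite{plfng21}. Following an observation of Zhu and Gastpar, it is shown numerically in \cite{lfpng18} that, near $1.8$ dB, ternary inputs beat both the lattice rate and decoding both messages.

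Less is known about converses. Niesen and Whiting \cite{nw12} studied the degrees of freedom. Sen, Lim, and Kim \cite{slk18} proved outer bounds for a particular ensemble of random coset codes. Zhu, Lim, and Gastpar \cite{zlg17} showed that a code which is good for computing at one receiver is limited as a multiple-access code at another. To our knowledge, the cut-set bound \cite[Theorem 14]{ng11} has remained the best bound for arbitrary codes on the Gaussian channel.

Several of our tools are borrowed. Auxiliary receivers were developed as a converse technique by Gohari and Nair \cite{gn22}. The derivatives of mutual information that we use, and its concavity in the SNR matrix, come from \cite{gsv05,pv06,pp09,rpd18}. One step resembles the proof of the entropy power inequality by Verd\'u and Guo \cite{vg06}. Our low-SNR scheme uses the sparse superposition codes of Joseph and Barron \cite{jb12}. Its gain comes from decoding an unordered list, as in Polyanskiy's model of random access \cite{pol17}.

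\subsection{Summary of Paper Results}

\begin{itemize}
\item Theorem \ref{t:sym} gives the capacity for decoding an equation over a finite field when all SNRs are at least $30$ ($14.8$ dB).
\item Theorem \ref{t:region} gives the capacity region for unequal rates under the same condition.
\item Theorem \ref{t:two} lowers the threshold to $121/18$ ($8.3$ dB) for two transmitters with equal gains, and shows that the cut-set bound is never tight for them.
\item Theorem \ref{t:low} gives a new achievable rate for that channel, which beats the time-sharing scheme of \cite{wnps10} for all $P<e-\half$.
\end{itemize}
We do not determine the capacity below these thresholds.

\section{Problem Statement}

Logarithms are natural, and $t_+=\max(t,0)$. We write $e_\ell$ for the $\ell$th unit vector, $\one$ for the all-ones vector, and $\preceq$ for the positive semidefinite order. Inequalities between vectors are entrywise.

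\begin{definition}[Codes and Channel]
There are $L\ge2$ transmitters with independent messages $w_1,\dots,w_L$, where $w_\ell$ is uniform on a set of size $e^{nR_\ell}$. Transmitter $\ell$ maps $w_\ell$ to $x_\ell\in\R^n$ with $\|x_\ell\|^2\le nP$. The relay observes
\begin{align*}
y=\sum_{\ell=1}^L h_\ell x_\ell+z,\qquad z\sim\mathcal N(0,I).
\end{align*}
The channel vector $h$ is fixed, and the code may depend on it.
\end{definition}

\begin{definition}[Computation Capacity]
Let the messages lie in $\F_p^k$, and let the relay estimate $u=w_1\oplus\dots\oplus w_L$. The \emph{computation capacity} $C(h,P)$ is the supremum of the limiting rates $\frac kn\log p$ of sequences of codes whose average probability of error tends to zero. The prime $p$ may depend on $n$. For $h=(1,1)$ we write $C(P)$.
\end{definition}

Any other equation with non-zero coefficients in $\F_p$ has the same capacity, since each transmitter can relabel its messages. For unequal rates we keep only the property that makes an equation useful: it reveals any one message to a node that knows the others.

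\begin{definition}[Computation Capacity Region]
A function $u=u(w_1,\dots,w_L)$ is \emph{admissible} if it is one-to-one in each argument when the other arguments are fixed. The region $\mathcal C(h,P)$ consists of all $(R_1,\dots,R_L)\ge0$ for which there is a sequence of codes and admissible functions, with limiting rates at least $R_1,\dots,R_L$, such that the relay decodes $u$ with average probability of error tending to zero.
\end{definition}

\begin{remark}
Sums over any finite group are admissible, as are the zero-padded equations of \cite{ng11} with non-zero coefficients. All of our upper bounds hold for every admissible function, and they use only $\E\|x_\ell\|^2\le nP$.
\end{remark}

\section{Main Results}

\begin{theorem}\label{t:sym}
If $h_\ell^2P\ge30$ for every $\ell$, then
\begin{align*}
C(h,P)=\max_{\alpha>0}\ \half\log\frac{P}{\alpha^2+P\sum_{\ell}(1-\alpha|h_\ell|)_+^2}.
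\end{align*}
In particular, $C(\one,P)=\half\log(\frac1L+P)$ for every $L$ and every $P\ge30$.
\end{theorem}

This will be deduced from the following description of the whole region.

\begin{theorem}\label{t:region}
If $h_\ell^2P\ge30$ for every $\ell$, then $\mathcal C(h,P)$ is the set of non-negative rate tuples such that
\begin{align}
\sum_{\ell}c_\ell\,e^{R_\ell}\le\sqrt{\|c\|^2+P\Big(\sum_\ell c_\ell|h_\ell|\Big)^2}\qquad\text{for all }c\in[0,\infty)^L. \label{e:region}
\end{align}
\end{theorem}

Both theorems are proved in Section \ref{s:general}. Achievability is due to \cite{ng11} and \cite{zg17}, respectively. The converses are new.

\begin{example}
The choices $c=e_\ell$ in \eqref{e:region} give the cut-set bound. The choice $c_\ell=|h_\ell|$ is met with equality by $R_\ell=\half\log(h_\ell^2/\|h\|^2+h_\ell^2P)$. For $L=2$ these are the rates of \cite{ncl10}, which therefore lie on the boundary of the capacity region.
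\end{example}

\begin{remark}
In a network with several relays, these upper bounds apply to each relay after the messages absent from its equation are revealed to it. For complex channels, the transmitters can undo the phases. This leaves $2n$ real channel uses at the same SNRs, so the rates double.
\end{remark}

For the channel in the open problem of \cite{ng11} we can say more.

\begin{theorem}\label{t:two}
(a) $C(P)=\half\log(\half+P)$ for all $P\ge121/18$.

(b) $C(P)<\half\log(1+P)$ for all $P>0$.
\end{theorem}

The proof is in Section \ref{s:two}. Part (b) extends to $h=\one$ and any $L$ by revealing all but two of the messages.

Some threshold is necessary in part (a). Decoding both messages achieves $\frac14\log(1+2P)$, and time-sharing this with the lattice code \cite{wnps10} achieves
\begin{align*}
R_{\rm TS}(P)=\begin{cases}
\frac14\log(1+2P), & P\le\frac{e-1}2,\\
(1+2P)/(4e), & \frac{e-1}2\le P\le e-\half,\\
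\half\log(\half+P), & P\ge e-\half.
\end{cases}
\end{align*}
Theorem \ref{t:two} might suggest that $C=R_{\rm TS}$ everywhere. This is false.

\begin{theorem}\label{t:low}
$C(P)>\frac14\log(1+2P)$ for all $P>0$, and $C(P)>R_{\rm TS}(P)$ for all $0<P<e-\half$.
\end{theorem}

The proof is in Section \ref{s:low}.

\section{Gaussian Channels with a Matrix SNR}\label{s:tools}

Let $X_1,\dots,X_L\in\R^n$ be independent, each taking finitely many values, with $\E\|X_\ell\|^2\le nP_\ell$. Let $X$ be the $L\times n$ matrix with these rows, and let $\mathbf P=\diag(P_1,\dots,P_L)$. For an $L\times L$ matrix $Q\succeq0$, let $Y_Q=Q^{1/2}X+Z$, where $Z$ is independent noise with i.i.d.\ $\mathcal N(0,1)$ entries. Any observation $AX+Z$ with $A^TA=Q$ is equivalent to $Y_Q$. If $Q\preceq Q'$, then $Y_Q$ is a degraded version of $Y_{Q'}$. Define
\begin{align*}
\Psi(Q)=\tfrac1nI(X;Y_Q),\qquad
\mathsf M(Q)=\tfrac1n\E\big[(X-\E[X|Y_Q])(X-\E[X|Y_Q])^T\big].
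\end{align*}

We use the following known formulas, with $S=Q\otimes I_n$.

\begin{lemma}[\cite{pv06,pp09,rpd18}]\label{l:immse}
Let $\xi$ be any random vector with finitely many values. For $S\succeq0$, let $\eta=S^{1/2}\xi+Z$ with $Z$ independent and standard Gaussian, and let $\Sigma=\operatorname{Cov}(\xi|\eta)$. Along any segment in the positive semidefinite cone,
\begin{align*}
d\,I(\xi;\eta)=\half\,\E\tr(\Sigma\,dS),\qquad d\,\E\Sigma=-\E[\Sigma\,dS\,\Sigma].
\end{align*}
In particular, $I(\xi;\eta)$ is non-decreasing and concave in $S$.
\end{lemma}

It is convenient to index a channel by the error covariance $K=(\mathbf P^{-1}+Q)^{-1}$ that Gaussian inputs would have.

\begin{definition}[Deficit]
For $0\prec K\preceq\mathbf P$, let $Q=K^{-1}-\mathbf P^{-1}$ and
\begin{align*}
D(K)=\half\log\frac{\det\mathbf P}{\det K}-\Psi(Q),\qquad N(K)=K^{-1}-K^{-1}\mathsf M(Q)K^{-1}.
\end{align*}
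We write $\Psi_\ell,\mathsf M_\ell,D_\ell,N_\ell$ for the corresponding scalar functions of $X_\ell$ alone.
\end{definition}

\begin{lemma}\label{l:deficit}
Let $0\prec K\preceq K'\preceq\mathbf P$. Then $N(K)\succeq N(K')\succeq0$ and $D(K)\ge D(K')\ge0$. Moreover, $dD=-\half\tr(N\,dK)$, and
\begin{gather}
\half\tr\big(N(K')(K'-K)\big)\le D(K)-D(K')\le\half\tr\big(N(K)(K'-K)\big), \label{e:slope}\\
N(K)_{\ell\ell}\le N_\ell\big(1/(K^{-1})_{\ell\ell}\big). \label{e:diag}
\end{gather}
\end{lemma}

\begin{IEEEproof}
Let $J=K^{-1}$, so that $dQ=dJ=-J\,dK\,J$. Lemma \ref{l:immse} gives $dD=\half\tr((K-\mathsf M)\,dJ)=-\half\tr(N\,dK)$.

Let $\tilde J=J\otimes I_n$, and let $\Sigma$ be the conditional covariance of the stacked vector $(X_1,\dots,X_L)$. The entries of $N$ are the normalized traces of the $n\times n$ blocks of $\tilde J-\tilde J(\E\Sigma)\tilde J$. By Lemma \ref{l:immse}, the differential of this matrix is
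\begin{align*}
\E\big[(I-\tilde J\Sigma)\,d\tilde J\,(I-\Sigma\tilde J)\big],
\end{align*}
which is positive semidefinite when $dJ\succeq0$. Hence $N(K)\succeq N(K')\succeq N(\mathbf P)$. By independence, $\mathsf M(0)$ is diagonal with entries at most $P_\ell$, so $N(\mathbf P)\succeq0$. Integrating $dD$ along the segment from $K$ to $K'$ gives \eqref{e:slope}. Since $D(\mathbf P)=0$, it follows that $D(K)\ge D(K')\ge0$.

Finally, $(J\mathsf MJ)_{\ell\ell}$ is the normalized minimum mean-square error for estimating $\sum_jJ_{\ell j}X_j$ from $Y_Q$. Revealing all $X_j$ with $j\ne\ell$ can only lower this error, and lowers it to $J_{\ell\ell}^2\mathsf M_\ell(Q_{\ell\ell})$. This is \eqref{e:diag}.
\end{IEEEproof}

\section{Upper Bounds}

\subsection{Auxiliary Relays}

Fix a code and an admissible function $u$, and put $\epsilon_n=\frac1nH(u|y)$. Let each $X_\ell$ be a fixed non-zero multiple of $x_\ell$, with the corresponding power bound $P_\ell$. Then $y$ is equivalent to $Y_{Q_0}$ for some $Q_0\succeq0$. Let $K_0=(\mathbf P^{-1}+Q_0)^{-1}$.

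\begin{lemma}\label{l:aux}
Let $\lambda\in\R^L$ be a probability vector. Let $K_1,\dots,K_L,K_*$ be positive definite matrices, each $\preceq\mathbf P$, such that
\begin{align}
K_*^{-1}\succeq K_0^{-1}\qquad\text{and}\qquad K_*^{-1}\succeq\sum_\ell\lambda_\ell K_\ell^{-1}. \label{e:cond}
\end{align}
Then, with $k_\ell=1/(K_\ell^{-1})_{\ell\ell}$,
\begin{align*}
\sum_\ell\lambda_\ell R_\ell-\epsilon_n\le\sum_\ell\lambda_\ell\Big[\half\log\frac{P_\ell\det K_\ell}{k_\ell\det K_*}+D(K_\ell)-D_\ell(k_\ell)\Big]-D(K_*).
\end{align*}
\end{lemma}

\begin{IEEEproof}
Let $w_{-\ell}$ denote all messages except $w_\ell$. Admissibility gives $nR_\ell=H(u|w_{-\ell})$. Thus, for every $Q\succeq0$,
\begin{align}
nR_\ell=I(u;Y_Q|w_{-\ell})+H(u|Y_Q,w_{-\ell})\le n\Psi_\ell(Q_{\ell\ell})+H(u|Y_Q). \label{e:cut}
\end{align}
Let $\Phi(Q)=\frac1nI(X;Y_Q|u)$. Since $u-X-Y_Q$ is a Markov chain,
\begin{align}
\tfrac1nH(u|Y_Q)=\tfrac1nH(u)-\Psi(Q)+\Phi(Q). \label{e:equiv}
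\end{align}
Let $Q_\ell=K_\ell^{-1}-\mathbf P^{-1}$ and $Q_*=K_*^{-1}-\mathbf P^{-1}$. Lemma \ref{l:immse}, applied to the law of $X$ given each value of $u$, shows that $\Phi$ is concave and non-decreasing. The second condition in \eqref{e:cond} therefore gives $\sum_\ell\lambda_\ell\Phi(Q_\ell)\le\Phi(Q_*)$. The first gives $H(u|Y_{Q_*})\le n\epsilon_n$. Using \eqref{e:equiv} at each $Q_\ell$ and at $Q_*$, we obtain
\begin{align*}
\tfrac1n\sum_\ell\lambda_\ell H(u|Y_{Q_\ell})\le\epsilon_n+\Psi(Q_*)-\sum_\ell\lambda_\ell\Psi(Q_\ell).
\end{align*}
Now average \eqref{e:cut} with $Q=Q_\ell$, and express $\Psi$ and $\Psi_\ell$ through $D$ and $D_\ell$.
\end{IEEEproof}

If the probability of error is $P_e$, Fano's inequality gives $\epsilon_n\le\frac1n\log2+P_e\sum_\ell R_\ell$. Also, \eqref{e:cut} with $Q=Q_0$ gives $R_\ell\le\half\log(1+h_\ell^2P)+\epsilon_n$. Hence the rates stay bounded, and $\epsilon_n\to0$, along any sequence of codes with $P_e\to0$.

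\subsection{Two Transmitters with Equal Gains}\label{s:two}

Let $h=(1,1)$ and $R_1=R_2=R$. Take $X_\ell=x_\ell/\sqrt P$, so that $\mathbf P=I$. In this subsection we index deficits by SNR:
\begin{align*}
D[Q]=D\big((I+Q)^{-1}\big),\qquad D_\ell[q]=D_\ell\big(1/(1+q)\big),\qquad\bar D[q]=\half\big(D_1[q]+D_2[q]\big).
\end{align*}
Let $v_\pm=(1,\pm1)^T/\sqrt2$ and $Q(s)=2Pv_+v_+^T+s\,v_-v_-^T$. The true channel is $Q(0)$.

Let $f=(f_1,f_2)^T$ satisfy $(f_1+f_2)^2\le4P$. Put $\tilde f=(f_2,f_1)^T$ and $s=\half(f_2-f_1)^2$. Then
\begin{align*}
\half\big(ff^T+\tilde f\tilde f^T\big)=\half(f_1+f_2)^2v_+v_+^T+s\,v_-v_-^T\preceq Q(s).
\end{align*}
So Lemma \ref{l:aux} applies with $\lambda=(\half,\half)$, $Q_1=ff^T$, $Q_2=\tilde f\tilde f^T$ and $Q_*=Q(s)$. It gives
\begin{align}
R-\epsilon_n\le\Gamma(f)+E(f)-D[Q(s)]-\bar D[f_1^2], \label{e:twobound}
\end{align}
where
\begin{align*}
\Gamma(f)=\half\log\frac{(1+2P)(1+s)(1+f_1^2)}{1+\|f\|^2},\qquad E(f)=\half\big(D[ff^T]+D[\tilde f\tilde f^T]\big).
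\end{align*}

\begin{IEEEproof}[Proof of Theorem \ref{t:two}(a)]
Achievability is \eqref{e:ng}. For the converse we use \eqref{e:twobound} twice. Both choices of $f$ below satisfy $(f_1+f_2)^2\le4P$ and $\Gamma(f)=\half\log(\half+P)$.

First take $f=(5,6)^T/\sqrt5$, so that $s=\frac1{10}$ and $f_1^2=5$. Since $P\ge121/18$,
\begin{align*}
f^TQ(1)^{-1}f=\frac{121}{20P}+\frac1{10}\le1.
\end{align*}
Hence $ff^T\preceq Q(1)$, and likewise $\tilde f\tilde f^T\preceq Q(1)$. By Lemma \ref{l:deficit}, $E(f)\le D[Q(1)]$, so
\begin{align}
R-\epsilon_n\le\half\log(\half+P)+D[Q(1)]-\bar D[5]. \label{e:first}
\end{align}

Next take $f=(1,3)^T/\sqrt2$, so that $s=1$ and $\|f\|^2=5$. The entropy power inequality, in Lieb's form \cite{dct91}, says that for independent $A,B$ and $a^2+b^2=1$, the differential entropy of $aA+bB$ is at least the average of those of $A$ and $B$ with weights $a^2$ and $b^2$. Apply it to $\sqrt5X_1+Z_1$ and $\sqrt5X_2+Z_2$ with $(a,b)=f^T/\sqrt5$. This gives $D[ff^T]\le\frac1{10}D_1[5]+\frac9{10}D_2[5]$. The same bound holds for $\tilde f$ with the weights exchanged. Hence $E(f)\le\bar D[5]$, and
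\begin{align}
R-\epsilon_n\le\half\log(\half+P)+\bar D[5]-D[Q(1)]. \label{e:second}
\end{align}
Add \eqref{e:first} and \eqref{e:second}, and let $n\to\infty$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{t:two}(b)]
Take $f=\sqrt P\,(a,1)^T$ with $0<a\le1$, and write $\Gamma_a=\Gamma(f)$. Then $\Gamma_1=\half\log(1+P)$, and the derivative of $\Gamma_a$ at $a=1$ is $\frac P{1+P}-\frac P{1+2P}>0$. Fix $a<1$ with $\Gamma_a<\Gamma_1$.

Along $K=(I+tff^T)^{-1}$ we have $dK/dt=-ff^T/(1+t\|f\|^2)^2$. Since $N\succeq0$, we also have $f^TNf\le2\sum_\ell f_\ell^2N_{\ell\ell}$. By \eqref{e:diag},
\begin{align*}
\frac d{dt}D[tff^T]=\frac{f^TN(K)f}{2(1+t\|f\|^2)^2}
\le\sum_{\ell=1}^2\frac{f_\ell^2\,N_\ell\big(1/(1+tf_\ell^2)\big)}{(1+tf_\ell^2)^2}
=2\,\frac d{dt}\sum_{\ell=1}^2D_\ell[tf_\ell^2].
\end{align*}
Integrate over $0\le t\le1$, use $f_\ell^2\le P$, and repeat for $\tilde f$. This gives $E(f)\le4\bar D[P]$. On the other hand, \eqref{e:cut} with $Q=Q_0$ gives $\bar D[P]\le\Gamma_1-R+\epsilon_n$. Substituting both bounds in \eqref{e:twobound} yields $C(P)\le\frac15\Gamma_a+\frac45\Gamma_1<\Gamma_1$.
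\end{IEEEproof}

\subsection{Any Number of Transmitters and Arbitrary Gains}\label{s:general}

Let $g_\ell=|h_\ell|\sqrt P$ and $G=I+gg^T$, so that the right side of \eqref{e:region} is $\sqrt{c^TGc}$. Throughout this subsection, $g_\ell^2\ge30$ for all $\ell$.

\begin{lemma}\label{l:weighted}
Let $c\ge0$ satisfy $c^TGc=1$. Put $\beta=Gc$ and $\lambda_\ell=c_\ell\beta_\ell$. Then, for every code and admissible function,
\begin{align*}
\Delta:=\sum_\ell\lambda_\ell(R_\ell-\log\beta_\ell)-\epsilon_n\le0.
\end{align*}
\end{lemma}

\begin{IEEEproof}
\emph{Step 1: Scaling.} Note that $\lambda$ is a probability vector. Let $\gamma=g^Tc$. Then
\begin{align}
\beta=c+\gamma g,\qquad\|c\|^2+\gamma^2=1,\qquad\gamma^2\ge30\|c\|^2. \label{e:gamma}
\end{align}
Hence $\beta_\ell^2\ge30\gamma^2\ge900/31>29$. Take $X_\ell=\operatorname{sign}(h_\ell)\beta_\ell x_\ell/\sqrt P$ and $P_\ell=\beta_\ell^2$, so that $\mathbf P\succeq29I$. With $B=\diag(\beta)$ we have $K_0^{-1}=B^{-1}GB^{-1}$, and therefore $K_0^{-1}\lambda=\one$.

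Any $r\in\R^L$ can be written as $r=v+\xi\lambda$ with $\xi=\one^Tr$ and $v\perp\one$. The vector $\tilde v=B^{-1}v$ is orthogonal to $\beta$, so $\gamma\,g^T\tilde v=-c^T\tilde v$. By \eqref{e:gamma}, $(g^T\tilde v)^2\le\|\tilde v\|^2/30$. Thus
\begin{align}
r^TK_0^{-1}r=\tilde v^TG\tilde v+\xi^2\le\frac{31}{30\cdot29}\|v\|^2+\xi^2\le\frac{\|v\|^2}{20}+\xi^2. \label{e:true}
\end{align}

\emph{Step 2: A family of auxiliary relays.} Let $\Pi$ be the orthogonal projection onto $\one^\perp$. Let $S$ be symmetric with $16\Pi\preceq S\preceq20\Pi$, and let $S^+$ be its pseudo-inverse. If $\one^Tb=1$ and $\theta>0$, then $S+\theta bb^T$ is the covariance of the sum of a Gaussian vector in $\one^\perp$ and an independent Gaussian multiple of $b$. Writing down the density of this sum shows that
\begin{align}
r^T(S+\theta bb^T)^{-1}r=(r-\xi b)^TS^+(r-\xi b)+\xi^2/\theta, \label{e:inverse}
\end{align}
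and that $\det(S+\theta bb^T)/\theta$ depends only on $S$.

For $2\le\theta\le8$, take $K_\ell=S+\theta e_\ell e_\ell^T$ and $K_*=S+\lambda\lambda^T$. These matrices are all $\preceq29I\preceq\mathbf P$. By \eqref{e:inverse}, $r^TK_*^{-1}r=v^TS^+v+\xi^2$, so \eqref{e:true} gives the first condition in \eqref{e:cond}. For the second, let $d_\ell=e_\ell-\lambda$. These vectors satisfy
\begin{align}
d_\ell\perp\one,\qquad\|d_\ell\|^2\le2,\qquad\sum_\ell\lambda_\ell d_\ell=0,\qquad\sum_\ell\lambda_\ell d_\ell d_\ell^T=\diag(\lambda)-\lambda\lambda^T. \label{e:d}
\end{align}
Since $r-\xi e_\ell=v-\xi d_\ell$,
\begin{align*}
\sum_\ell\lambda_\ell\,r^TK_\ell^{-1}r=v^TS^+v+\xi^2\Big(\sum_\ell\lambda_\ell d_\ell^TS^+d_\ell+\frac1\theta\Big)\le v^TS^+v+\xi^2\Big(\frac18+\frac12\Big),
\end{align*}
as required. Finally, $k_\ell=\theta$ by \eqref{e:inverse}, and $\det K_\ell=\theta\det K_*$. Lemma \ref{l:aux} therefore gives
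\begin{align}
\Delta\le\sum_m\lambda_m\big[D(S+\theta e_me_m^T)-D_m(\theta)\big]-D(S+\lambda\lambda^T). \label{e:family}
\end{align}

\emph{Step 3: Two applications.} Let $S_\ell=20\Pi-2d_\ell d_\ell^T$. By \eqref{e:d}, $16\Pi\preceq S_\ell\preceq20\Pi$. Since $\lambda=e_\ell-d_\ell$, we have $\lambda\lambda^T\preceq2e_\ell e_\ell^T+2d_\ell d_\ell^T$, that is,
\begin{align*}
S_\ell+\lambda\lambda^T\preceq20\Pi+2e_\ell e_\ell^T.
\end{align*}
Apply \eqref{e:family} with $(S,\theta)=(20\Pi,2)$ and use the monotonicity of $D$:
\begin{align*}
\Delta\le\sum_\ell\lambda_\ell D(S_\ell+\lambda\lambda^T)-D(20\Pi+\lambda\lambda^T)-\sum_j\lambda_jD_j(2).
\end{align*}
For each $\ell$, apply \eqref{e:family} again with $(S,\theta)=(S_\ell,8)$, dropping the terms $D_m(8)\ge0$:
\begin{align*}
\Delta\le\sum_m\lambda_mD(S_\ell+8e_me_m^T)-D(S_\ell+\lambda\lambda^T).
\end{align*}
Average the second bound over $\ell$ and add it to the first. The matrix $20\Pi+\lambda\lambda^T+8e_me_m^T$ is $\preceq29I$, so its deficit is defined and is at most $D(20\Pi+\lambda\lambda^T)$. Hence
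\begin{align}
2\Delta\le\sum_{\ell,m}\lambda_\ell\lambda_m\Big[D(S_\ell+8e_me_m^T)-D(20\Pi+\lambda\lambda^T+8e_me_m^T)\Big]-\sum_j\lambda_jD_j(2). \label{e:sum}
\end{align}

\emph{Step 4: The remaining deficits.} Let $A_m=16\Pi+8e_me_m^T$. The two matrices inside the bracket in \eqref{e:sum} are both $\succeq A_m$, and they differ by $2d_\ell d_\ell^T+\lambda\lambda^T$. By \eqref{e:slope} and the monotonicity of $N$, the bracket is at most $\half\tr\big(N(A_m)(2d_\ell d_\ell^T+\lambda\lambda^T)\big)$. By \eqref{e:d}, its average over $\ell$ is at most
\begin{align*}
\half\tr\big(N(A_m)(2\diag(\lambda)-\lambda\lambda^T)\big)\le\sum_j\lambda_jN(A_m)_{jj}.
\end{align*}
By \eqref{e:inverse}, $(A_m^{-1})_{jj}=\frac1{16}\|e_j-e_m\|^2+\frac18\le\frac14$. So \eqref{e:diag}, the monotonicity of $N_j$, and the scalar case of \eqref{e:slope} give
\begin{align*}
N(A_m)_{jj}\le N_j(4)\le D_j(2)-D_j(4)\le D_j(2).
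\end{align*}
The right side of \eqref{e:sum} is therefore at most zero.
\end{IEEEproof}

The matching inner bound is known.

\begin{lemma}[{Zhu--Gastpar \cite[Theorem 1]{zg17}}]\label{l:zg}
For any $\beta\in(0,\infty)^L$, the region $\mathcal C(h,P)$ contains every tuple with $0\le R_\ell\le\half\log\big(\beta_\ell^2/\beta^TG^{-1}\beta\big)$ for all $\ell$.
\end{lemma}

The statement in \cite{zg17} concerns a sum reduced modulo a coarse lattice. Their decoder, however, recovers the unreduced sum $\sum_\ell\tilde t_\ell$ of lattice points. Once the dithers are fixed as in \cite[Appendix C]{ng11}, each $\tilde t_\ell$ is a one-to-one function of $w_\ell$, so this sum is admissible.

\begin{IEEEproof}[Proof of Theorem \ref{t:region}]
Given a non-negative rate tuple, let $c$ maximize $\sum_\ell c_\ell e^{R_\ell}$ subject to $c\ge0$ and $c^TGc\le1$, and let $\mu$ be the maximum. Then $c^TGc=1$, and \eqref{e:region} is the statement $\mu\le1$. With $\beta=Gc$, the Karush--Kuhn--Tucker conditions give
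\begin{align}
e^{R_\ell}\le\mu\beta_\ell\quad\text{for all }\ell,\quad\text{with equality if }c_\ell>0. \label{e:kkt}
\end{align}
(The multiplier is seen to equal $\mu$ by taking the inner product with $c$.)

If the tuple lies in $\mathcal C(h,P)$, then Lemma \ref{l:weighted} gives, as $n\to\infty$,
\begin{align*}
\log\mu=\sum_\ell\lambda_\ell(R_\ell-\log\beta_\ell)\le0.
\end{align*}
Conversely, if $\mu\le1$, then $e^{R_\ell}\le\beta_\ell$ and $\beta^TG^{-1}\beta=1$, so Lemma \ref{l:zg} applies.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{t:sym}]
For achievability, fix $\alpha>0$ and let transmitter $\ell$ multiply its codeword by $\operatorname{sign}(h_\ell)\min\{1,1/(\alpha|h_\ell|)\}$. The resulting gains $h'_\ell$ satisfy $1-\alpha h'_\ell=(1-\alpha|h_\ell|)_+$. Now apply \eqref{e:ng} to $h'$ with $a=\one$.

For the converse, let $R$ be achievable, so that $(R,\dots,R)\in\mathcal C(h,P)$. Take $c$ and $\beta$ as in \eqref{e:kkt}. Then $e^{-R}\beta_\ell\ge1$ for all $\ell$. Put $\alpha=\gamma e^{-R}\sqrt P$. By \eqref{e:gamma} and $c_\ell\ge0$,
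\begin{align*}
e^{-R}c_\ell=e^{-R}\beta_\ell-\alpha|h_\ell|\ge(1-\alpha|h_\ell|)_+.
\end{align*}
Therefore $e^{-2R}=e^{-2R}(\gamma^2+\|c\|^2)\ge\alpha^2/P+\sum_\ell(1-\alpha|h_\ell|)_+^2$.
\end{IEEEproof}

\section{Sparse Superposition}\label{s:low}

We return to $h=(1,1)$. Both transmitters will use the same dictionary, divided into sections, and each will send the sum of one word from every section. To compute a sum, the relay need not learn which transmitter chose which word. This saves one bit per section, and we show that the saving outweighs the cost of using sections of finite size.

Write $[M]=\{1,\dots,M\}$. Let $V_1,V_2$ be independent and uniform on $[M]^T$. Given a map $x:[M]^T\to\R^n$, let $Y=x(V_1)+x(V_2)+z$. The first lemma supplies an outer code. It is a version of the nested linear coding theorems of \cite{pp13,lfpng18}, and a short proof is in Appendix \ref{s:outer}.

\begin{lemma}\label{l:outer}
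Suppose $\E\|x(V_1)\|^2<nP$. Using $b\to\infty$ blocks of length $n$, the modulo-$p$ sum can be decoded at any rate below $\frac1n\big(T\log M-H(V_1+V_2|Y)\big)$. This holds for any sequence of primes $p>M$ with $\log p=o(b)$.
\end{lemma}

For the inner code, fix $P>0$, let $M\to\infty$, and set
\begin{align*}
m=\log M,\qquad T=\lceil m^3\rceil,\qquad C_0=\half\log(1+2P),\qquad n=\big\lceil T(2m-\tfrac14)/C_0\big\rceil.
\end{align*}
Draw words $a_{i,v}\sim\mathcal N(0,\frac PTI_n)$ independently for $i\in[T]$ and $v\in[M]$, and let $x(v_1,\dots,v_T)=\sum_ia_{i,v_i}$. For large $M$ we have $nC_0<2T\log M$, so the pair $(V_1,V_2)$ is sent above the sum capacity. Nevertheless, the following holds, as shown in Appendix \ref{s:inner}.

\begin{lemma}\label{l:inner}
The vector $V_1+V_2$ can be decoded from $Y$ with probability of error $O(m^{-2})$, averaged over the dictionary.
\end{lemma}

\begin{IEEEproof}[Proof of Theorem \ref{t:low}]
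The variable $\|x(V_1)\|^2$ has mean $nP$ and variance $2nP^2$. By Chebyshev's inequality, its conditional mean given the dictionary is below $(n+3\sqrt n)P$ with probability at least $7/9$. By Markov's inequality and Lemma \ref{l:inner}, some dictionary has this property and also has probability of error $O(m^{-2})$. Fix it, and append $\lceil3\sqrt n\rceil$ zeros to each codeword so that the power condition of Lemma \ref{l:outer} holds.

The padding has length $O(m^2)=o(T)$. By Fano's inequality,
\begin{align*}
H(V_1+V_2|Y)\le\log2+O(m^{-2})\,T\log(2M)=o(T).
\end{align*}
Lemma \ref{l:outer} now gives
\begin{align*}
C(P)\ge C_0\,\frac{m-o(1)}{2m-\frac14+o(1)},
\end{align*}
which exceeds $C_0/2=\frac14\log(1+2P)$ when $M$ is large enough.

This also proves the second claim for $P\le\frac{e-1}2$. For $\frac{e-1}2<P<e-\half$, time-share the new code at power $\frac{e-1}2$ with the lattice code at power $e-\half$. The two codes can use the same field, because the prime in \cite{ng11} may be taken to grow polynomially in the blocklength. The result lies strictly above the chord $R_{\rm TS}$.
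\end{IEEEproof}

\section{Conclusions}

Above a constant SNR, which depends neither on the number of transmitters nor on the spread of the gains, nested lattice codes achieve the entire computation capacity region of a single relay. Their gap to the cut-set bound is therefore an inherent cost of computation.

Some questions remain. For two transmitters with equal gains, the least power from which the lattice rate is optimal lies between $e-\half\approx2.22$ and $121/18\approx6.72$. We do not know its value, nor the capacity at smaller powers, where Theorem \ref{t:low} rules out the obvious candidate. Our bounds also assume that the relay decodes a function of the messages, so they do not settle the capacity of the two-way relay channel under arbitrary relaying.

\appendices

\section{The Outer Code}\label{s:outer}

We prove Lemma \ref{l:outer} by random binning, in the style of \cite{yag14}. Let $H=H(V_1+V_2|Y)$ and let $\eta>0$ be small. Choose integers $k,k'$ with
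\begin{align*}
k'\log p=b(H+\eta)+o(b),\qquad(k+k')\log p=b(T\log M-\eta)+o(b).
\end{align*}
Let $A\in\F_p^{k\times Tb}$ and $A'\in\F_p^{k'\times Tb}$ be independent and uniform.

Consider first an ideal system. Here $V_1^b,V_2^b$ are independent and uniform on $[M]^{Tb}\subset\F_p^{Tb}$, they are sent block by block through the map $x$, and we set $w_\ell=AV_\ell^b$ and $s_\ell=A'V_\ell^b$. By the law of large numbers, $Y^b$ determines a list of at most $e^{b(H+\eta/2)}$ vectors which contains $V_1^b\oplus V_2^b$ with probability tending to one. Each other vector in the list is mapped by $A'$ to $s_1\oplus s_2$ with probability $p^{-k'}$. So a relay that knows $s_1,s_2$ recovers $V_1^b\oplus V_2^b$, and hence $w_1\oplus w_2$, with probability tending to one. The power constraint also holds with probability tending to one.

In the real system, $w_\ell$ and $s_\ell$ are independent and uniform, and $s_\ell$ is known to the relay. Transmitter $\ell$ draws $V_\ell^b$ from its ideal conditional law given $(A,A',w_\ell,s_\ell)$, or arbitrarily if that law is undefined. By the leftover hash lemma, the ideal law of $(w_\ell,s_\ell)$ given $(A,A')$ has expected total variation distance at most $\half(p^{k+k'}/M^{Tb})^{1/2}\to0$ from the uniform law. Hence the two systems are within $o(1)$ in total variation.

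Replace any codeword that violates the power constraint by zero, and fix a good realization of all randomness other than the messages and the noise. The rate tends to $(T\log M-H-2\eta)/n$.

\section{The Inner Code}\label{s:inner}

We prove Lemma \ref{l:inner}. Implied constants may depend on $P$. A \emph{pattern} is a set consisting of two distinct words from each section. With probability at least $1-T/M$, the vectors $V_1$ and $V_2$ differ in every section. They then define a pattern $\mathcal S$, which determines $V_1+V_2$. Condition on such values of $V_1,V_2$. The decoder outputs the pattern whose sum is closest to $Y$.

For $F\subseteq\mathcal S$ of size $j\ge1$, define
\begin{align*}
r_F=z+\sum_{a\in F}a,\qquad\sigma_j^2=1+\frac{jP}T,\qquad\zeta_F=\half\Big(\|z\|^2-\frac{\|r_F\|^2}{\sigma_j^2}\Big),\qquad\omega=\min(j,2T-j).
\end{align*}

\emph{One competitor.} Let $\mathcal S'$ be a pattern with $\mathcal S\setminus\mathcal S'=F$. Its residual is $r_F-\rho$, where $\rho\sim\mathcal N(0,\frac{jP}TI)$ is the sum of its $j$ new words. Given $z$ and the words of $\mathcal S$,
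\begin{align}
\Pr\big(\|r_F-\rho\|\le\|z\|\big)\le e^{\|z\|^2/2}\,\E e^{-\|r_F-\rho\|^2/2}=\sigma_j^{-n}e^{\zeta_F}. \label{e:pair}
\end{align}
Let $\kappa=P^2/(8(1+2P)^2)$. On $[0,1]$, the function $\half\log(1+2P\theta)$ has second derivative at most $-16\kappa$, so it is at least $\theta C_0+8\kappa\theta(1-\theta)$. At $\theta=j/(2T)$ we have $\theta(1-\theta)\ge\omega/(4T)$. Hence
\begin{align}
n\log\sigma_j\ge j(m-\tfrac18)+2\kappa\omega n/T. \label{e:concave}
\end{align}

\emph{Counting.} There are at most $(2T)^\omega$ sets $F$ of size $j$. Each contains both words of $\mathcal S$ in at least $(j-T)_+$ sections, and in such a section there are at most $M^2/2$ choices for the new pair. So the number of patterns with $|\mathcal S\setminus\mathcal S'|=j$ is at most
\begin{align}
(2T)^\omega M^j\,2^{-(j-T)_+}. \label{e:count}
\end{align}

\emph{Fluctuations.} Let $U,U'\in\R^n$ have i.i.d.\ coordinate pairs that are jointly Gaussian, with mean zero, unit variances and correlation $\varrho$. Then $W=\half(\|U\|^2-\|U'\|^2)$ is distributed as $\sqrt{1-\varrho^2}$ times the inner product of two independent standard Gaussian vectors. So $W$ has mean zero and variance at most $n$, and for $t^2\le\half$,
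\begin{align*}
\E e^{tW}=\big(1-t^2(1-\varrho^2)\big)^{-n/2}\le e^{nt^2(1-\varrho^2)}.
\end{align*}
If $1-\varrho^2\le\omega P/T$, the choice $t=\kappa/(2P)$ gives
\begin{align*}
\Pr(W>\kappa\omega n/T)\le e^{-\kappa^2\omega n/(4PT)}.
\end{align*}
For $j\le T$ this applies to $W=\zeta_F$, with $(U,U')=(z,r_F/\sigma_j)$. For $T<j<2T$ it applies to $W=\zeta_F-\zeta_{\mathcal S}$, with $(U,U')=(r_{\mathcal S}/\sigma_{2T},r_F/\sigma_j)$. Since $n/T=\Theta(m)$ and $\log T=O(\log m)$, the sum of these tail bounds over all such $F$ is $e^{-\Omega(m)}$. Also, $\Pr(\zeta_{\mathcal S}>T/20)\le400n/T^2=O(m^{-2})$. Thus, outside an event of probability $O(m^{-2})$,
\begin{align}
\zeta_F\le\kappa\omega n/T+\tfrac T{20}\,1\{j>T\}\qquad\text{for all }F. \label{e:good}
\end{align}

\emph{Union bound.} Let $\tau=4Te^{-\kappa n/T}=e^{-\Omega(m)}$, and combine \eqref{e:pair}--\eqref{e:good}. The patterns with a given $j\le T$ contribute at most
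\begin{align*}
\big(2Te^{1/8}e^{-\kappa n/T}\big)^j\le\tau^j.
\end{align*}
For $j>T$ we have $j-T=T-\omega$ and $j/8\le T/4$, so the contribution is at most
\begin{align*}
\tau^\omega\exp\big(-T(\log2-\tfrac14-\tfrac1{20})\big)\le\tau^\omega e^{-T/3}.
\end{align*}
The sum over $j$ is $e^{-\Omega(m)}$. The total probability of error is therefore $O(m^{-2})$.

\end{document}
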